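\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SP}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Si}{\Sigma^{\infty}}
\newcommand{\Oi}{\Omega^{\infty}}
\newcommand{\st}[1]{\langle #1\rangle^{s}}
\newcommand{\un}[1]{\langle #1\rangle^{\mathrm{un}}}
\newcommand{\BUk}{BU\langle 2k\rangle}
\newcommand{\MUk}{MU\langle 2k\rangle}
\DeclareMathOperator{\Map}{Map}
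\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator*{\colim}{colim}

\title{$K$-theory and the chromatic Sullivan conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the suspension spectrum of a space generates a mod $p$ Moore spectrum under colimits and extensions exactly when the space has nonzero reduced mod $p$ $K$-theory. Hence a map of spaces that is an isomorphism in any one $p$-adically nontrivial homology or cohomology theory is an isomorphism in mod $p$ $K$-theory. We also show that in bounded chromatic height, unstable Bousfield classes are governed by stable ones. This gives the Sullivan conjecture for every simply connected source of bounded height, for example every simply connected $K(n)$-local space.
\end{abstract}

\tableofcontents

\section{Introduction}

The space $BC_p$ behaves in opposite ways unstably and stably. By Miller's proof of the Sullivan conjecture \cite{Mil84}, no finite dimensional space detects it. On the other hand, every spectrum that is nonzero mod $p$ detects it. The second fact was announced by Hopkins and Smith, and Levy recently proved a sharper form of it.

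For a connective spectrum $Z$, let $\st{Z}$ be its \emph{connective Bousfield class}, the closure of $Z$ under colimits and extensions. For a connected pointed space $A$, let $\un{A}$ be its \emph{unstable Bousfield class}. This consists of the pointed spaces $X$ such that $\Map_*(A,Y)\simeq *$ implies $\Map_*(X,Y)\simeq *$ for all pointed $Y$.

\begin{thm}[Levy \cite{Lev25}]\label{thm:levy}
$\st{\Si BC_p}=\st{\Sigma\SP/p}$.
\end{thm}

Levy deduces that the Sullivan conjecture passes from $BC_p$ to infinite loop spaces (see also the earlier work of McGibbon \cite{McG97}). This raises two questions. Which spaces can play the role of $BC_p$? And which spaces can play the role of the infinite loop spaces? We answer the first question completely, and for the second we offer the following class.

\begin{definition}
A pointed space $X$ is \emph{eventually stable} if $\Map_*(V,X)$ is an infinite loop space for some finite pointed complex $V$ with $\tilde H_*(V;\FF_p)\neq0$. It has \emph{bounded height} if $\Map_*(V,X)$ is contractible for some such $V$.
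\end{definition}

Infinite loop spaces are eventually stable. Finite Postnikov towers have bounded height. So do all $K(n)$-local, $T(n)$-local and $E(n)$-local spaces, and all stages of the unstable chromatic tower of any space.

We call a connected space \emph{$p$-torsion} if all of its homotopy groups are abelian and $p$-power torsion. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $A$ be a connected pointed space with $\tilde H_m(A;\FF_p)\neq0$. The following are equivalent.
\begin{enumerate}
\item $\tilde K_*(A;\ZZ/p)\neq0$.
\item $\Sigma^m\SP/p\in\st{\Si A}$.
\item $\un{A}$ contains every $(m-1)$-connected, $p$-torsion, eventually stable space.
\end{enumerate}
\end{theorem}

There is no finiteness hypothesis on $A$, and $A=BC_p$ gives Theorem \ref{thm:levy}. The theorem determines the $p$-local Bousfield class of every space with nonzero reduced mod $p$ $K$-theory: it is that of the sphere if the space is rationally nontrivial, and that of $\SP/p$ otherwise. Put differently, $K$-theory is the weakest homology theory on spaces.

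\begin{corollary}\label{cor:weakest}
Let $E$ be any spectrum with $E/p\neq0$. A map of spaces that induces an isomorphism on $E_*$, or on $E^*$, induces an isomorphism on $K_*(-;\ZZ/p)$.
\end{corollary}

For $E=K(n)$ this is due to Bousfield \cite{Bou99} (see also Wilson \cite{Wil99}), and the homological statement for ring spectra then follows from the nilpotence theorem. We know of no earlier proof for general $E$, which may be acyclic for every Morava $K$-theory and for ordinary homology. It is the general case that determines Bousfield classes.

Condition (3) for $A=BC_p$ gives a chromatic form of the Sullivan conjecture. Like Levy's theorem, it extends Zabrodsky's result on finite Postnikov towers \cite{Zab87} to sources with infinitely many homotopy groups, but it needs no multiplication on the source.

\begin{theorem}\label{thm:sullivan}
Let $X$ be a connected, eventually stable space. Let $Y$ be a nilpotent $p$-complete space with $H_i(Y;\FF_p)=0$ for $i\gg0$. Then $\Map(B\pi_1X,Y)\to\Map(X,Y)$ is an equivalence.
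\end{theorem}

Thus no stage of the chromatic tower of a simply connected space admits an essential map to a $p$-completed sphere. As a consequence, a finite complex can be recovered after discarding any bounded range of heights. Let $L$ be the localization of spaces that inverts $BC_p\to *$ and the $\FF_p$-homology equivalences.

\begin{corollary}\label{cor:finite}
Let $Y$ and $Y'$ be $2$-connected finite complexes.
\begin{enumerate}
\item If $F$ is the fiber of a map from $Y$ to a $2$-connected eventually stable space, then $LF\simeq Y^\wedge_p$.
\item Let $V$ be a finite pointed complex with $\tilde H_*(V;\FF_p)\neq0$. If $f\colon Y\to Y'$ induces a bijection on $[\Sigma^iV,-]$ for all large $i$, then $f^\wedge_p$ is an equivalence.
\end{enumerate}
\end{corollary}

Part (1) for Postnikov sections is Neisendorfer's theorem \cite{Nei95}. Part (2) may be compared with the Whitehead theorem of Barthel, Heuts and Meier \cite{BHM21}, which uses the periodic homotopy groups of all heights.

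Our last theorem explains the contrast we began with: it can only occur at infinite height.

\begin{theorem}\label{thm:compare}
Let $A$ be a connected pointed space and $X$ a $p$-torsion space. Suppose that either
\begin{enumerate}
\item[(a)] $X$ is an $H$-space of bounded height, or
\item[(b)] $X$ is the suspension of a connected space, and $\un{A}$ contains a finite complex with nonzero reduced mod $p$ homology.
\end{enumerate}
Then $X\in\un{A}$ if and only if $\Si X\in\st{\Si A}$.
\end{theorem}

Bousfield proved this equivalence when $X$ is an infinite loop space \cite{Bou96}, and when $A$ and $X$ are finite $p$-torsion suspensions \cite{Bou94}. The height hypotheses cannot be dropped: take $A=BC_p$, and let $X$ be a $2$-connected mod $p$ Moore space or its loop space.

We prove the stable part of Theorem \ref{thm:main} using the $J$-homomorphism. As in \cite{Bou99}, a space with nonzero $K$-theory builds the highly connected covers of $BU$ and $U$. These build the cofiber of the unit $\SP\to\MUk$, and they also build $BP$. We then factor the unit through a Thom spectrum that is built from $BP$, by a method that Hovey and Ravenel used for connective cobordism spectra \cite{HR95}. The unstable results follow by a descending induction on height. That part rests on Bousfield's work on nullification and periodic homotopy groups \cite{Bou94,Bou96,Bou01}.

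Height one is special in Theorem \ref{thm:main}. For $n\geq2$ the space $K(\ZZ/p,n)$ is not $K(n)$-acyclic \cite{RW80}, but it has trivial stable cohomotopy by a theorem of Lee \cite{Lee92,Yua22}, so it builds no nonzero finite spectrum. Theorem \ref{thm:em} shows what it does build. We leave open the following case of the dichotomy conjecture discussed in \cite{HP99}.

\begin{question}
Suppose that a $K(1)$-acyclic space has nonzero reduced stable cohomotopy mod $p$. Does its connective Bousfield class contain a nonzero finite $p$-torsion spectrum?
\end{question}

\section{Connective Bousfield classes of spaces}

In this section we prove that conditions (1) and (2) of Theorem \ref{thm:main} are equivalent.

Suspension spectra are reduced. A spectrum $E$ is \emph{$p$-torsion} if $E[1/p]=0$. We write $\Loc(Z)$ for the localizing subcategory generated by $Z$. It is closed under tensoring with any spectrum, while $\st{Z}$ is closed under retracts and under tensoring with connective spectra. We need two known results.

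\begin{lemma}[{\cite[Lemma 2.1]{Lev25}}]\label{lem:levy}
If $Z$ is connective and $n\geq0$, then $\st{Z}=\st{\Sigma^nZ\oplus Z\otimes\ZZ}$.
\end{lemma}

\begin{proposition}[{\cite[Proposition 3.1]{Bou96}}]\label{prop:bousfield}
Let $A$ be a pointed space and $W$ a connective spectrum. Then $\Oi W\in\un{A}$ if and only if $W\in\st{\Si A}$.
\end{proposition}

In particular $QX=\Oi\Si X$ lies in $\un{X}$, and $W$ lies in $\st{\Si\Oi W}$. It follows that
\begin{equation}\label{eq:stabilize}
X\in\un{A}\ \Longrightarrow\ \Si X\in\st{\Si A},
\end{equation}
and that the converse holds when $X$ is an infinite loop space.

The next lemma lets us pass between $\st{Z}$ and $\Loc(Z)$.

\begin{lemma}\label{lem:loc}
Let $Z$ be a connective spectrum with $H_m(Z;\FF_p)\neq0$, and let $E$ be $p$-torsion. If $E\in\Loc(Z)$, then $\tau_{\geq r}E\in\st{Z}$ for all $r\geq m$. Conversely, if $\tau_{\geq r}E\in\st{Z}$ for some $r$, then $E\in\Loc(Z)$.
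\end{lemma}

\begin{proof}
The spectrum $\Sigma^m\FF_p$ is a retract of $Z\otimes\FF_p$. Hence $\st{Z}$ contains $\Sigma^rM$ for every $r\geq m$ and every $p$-power torsion abelian group $M$. So $\Loc(Z)$ contains all bounded above $p$-torsion spectra, which proves the converse statement.

Call a spectrum \emph{good} if one of its suspensions lies in $\st{Z}$. Good spectra form a stable subcategory, and it contains the $p$-torsion spectra with finitely many homotopy groups. By Lemma \ref{lem:levy} and the first paragraph, an $m$-connective good $p$-torsion spectrum lies in $\st{Z}$.

Let $\mathcal L$ be the class of $p$-torsion spectra $E$ for which $\tau_{\geq r}E$ is good. This condition does not depend on $r$. The class $\mathcal L$ is closed under shifts and cofibers, because $\tau_{\geq r}$ preserves cofiber sequences up to a single homotopy group. Taking $r=m$ shows that it is closed under sums. It contains $Z/p$, and therefore $\Loc(Z/p)$. Finally, a $p$-torsion $E\in\Loc(Z)$ satisfies $E\simeq E\otimes\Sigma^{-1}\SP/p^\infty\in\Loc(Z/p)$.
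\end{proof}

Write $\BUk=\Oi\Sigma^{2k}ku$ for $k\geq1$, and let $\MUk$ be the Thom spectrum of $\BUk\to BU$. The following lemma is the only place in this section where it matters that $A$ is a space.

\begin{lemma}\label{lem:covers}
Let $A$ be connected with $\tilde K_*(A;\ZZ/p)\neq0$ and $\tilde H_m(A;\FF_p)\neq0$. If $2k\geq m+2$, then $\Loc(\Si A)$ contains $(\Si\BUk)/p$ and $(\Si\Omega\BUk)/p$.
\end{lemma}

\begin{proof}
Both $KU/p$ and $K(1)\otimes\Si A$ are nonzero sums of shifts of $K(1)$. So $\Loc(\Si A)$ contains $KU/p$, and hence $KU/p^\infty$. Let $j\geq m$. By Lemma \ref{lem:loc}, $\Sigma^jku/p^\infty\in\st{\Si A}$. By Proposition \ref{prop:bousfield} and \eqref{eq:stabilize}, the suspension spectrum of $\Oi\Sigma^jku/p^\infty$ also lies in $\st{\Si A}$. The boundary map
\[
\Oi\Sigma^jku/p^\infty\longrightarrow\Oi\Sigma^{j+1}ku
\]
is a mod $p$ homology equivalence, since its fiber $\Oi\Sigma^jku[1/p]$ is $\FF_p$-acyclic. Now take $j=2k-1$ and $j=2k-2$.
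\end{proof}

It remains to build $\SP/p$ from these two spaces. Let $D=(\mathbb{CP}^\infty)^{\wedge k}$. The product of the standard $ku$-orientations of the factors is a map $D\to\BUk$. Its composite to $BU$ classifies $\xi=\prod_{i=1}^k(L_i-1)$, where $L_i$ is the canonical line bundle on the $i$th factor. Let $s_n\in H^{2n}(BU;\ZZ)$ be the additive characteristic class that takes the value $c_1^n$ on line bundles.

\begin{lemma}\label{lem:newton}
If $t\geq k$, then $s_{p^t-1}(\xi)$ is nonzero mod $p$.
\end{lemma}

\begin{proof}
Put $x_i=c_1(L_i)$. By additivity and inclusion-exclusion,
\[
s_n(\xi)=\sum_{I\subset\{1,\dots,k\}}(-1)^{k-|I|}\Big(\sum_{i\in I}x_i\Big)^n
=\sum_{\substack{a_1+\dots+a_k=n\\ a_1,\dots,a_k>0}}\binom{n}{a_1,\dots,a_k}x_1^{a_1}\cdots x_k^{a_k}.
\]
For $n=p^t-1$, take $a_i=(p-1)p^{i-1}$ for $i<k$ and $a_k=p^t-p^{k-1}$. Adding these numbers in base $p$ involves no carries, so their multinomial coefficient is prime to $p$.
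\end{proof}

We use this computation twice.

\begin{lemma}\label{lem:bp}
A shift of $BP$ is a retract of $BP\otimes\Si\BUk$.
\end{lemma}

\begin{proof}
Let $n=p^k-1$. The spaces $BU$ and $D$ have only even cells. So $s_n$ lifts to $\widetilde{BP}{}^{2n}(BU)$, and by Lemma \ref{lem:newton} some class in $\widetilde{BP}_{2n}(D)$ reduces to a homology class on which $s_n(\xi)$ is nonzero mod $p$. These two classes give $BP$-module maps
\[
\Sigma^{2n}BP\to BP\otimes\Si D\to BP\otimes\Si\BUk\to\Sigma^{2n}BP.
\]
The composite is an element of $\pi_0BP=\ZZ_{(p)}$ that is nonzero mod $p$, so it is an equivalence.
\end{proof}

For the second use we recall some facts about Steenrod operations. Cohomology now has $\FF_p$ coefficients. Let $\cP=H^*BP$ be the quotient of the Steenrod algebra by the two-sided ideal generated by the Bockstein. It acts on the cohomology of any spectrum with only even cells. Its dual is $\FF_p[\xi_1,\xi_2,\dots]$ with $|\xi_t|=2(p^t-1)$; at $p=2$ these are the squares of Milnor's generators. Let $P^s_t$ be dual to $\xi_t^{p^s}$ in the monomial basis. For $s<t$ we have $(P^s_t)^p=0$, and we set $H(M;P^s_t)=\ker P^s_t/\operatorname{im}(P^s_t)^{p-1}$.

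\begin{enumerate}
\item[(S1)] Let $\mathcal B\subset\cP$ be a sub-Hopf algebra. A bounded below $\mathcal B$-module $M$ is free if and only if $H(M;P^s_t)=0$ for all $P^s_t\in\mathcal B$ with $s<t$ \cite{AM71,MP72,MW81}.
\item[(S2)] Every finite subset of $\cP$ lies in a finite sub-Hopf algebra $\mathcal B$. For each such $\mathcal B$ there is a nonzero finite $p$-local spectrum with only even cells whose cohomology is free over $\mathcal B$. This is due to Mitchell and J. Smith; see \cite{Mit85}, \cite[Appendix C]{Rav92} and \cite{HR95}.
\item[(S3)] A bounded below $p$-local spectrum of finite type with only even cells and $\cP$-free cohomology is a sum of shifts of $BP$ \cite{BP66}.
\end{enumerate}

Extend $D\to\BUk$ to a loop map $\Omega\Sigma D\to\BUk$, and let $T$ be the resulting Thom spectrum. It is a ring spectrum of finite type with only even cells, and the unit of $\MUk$ factors as $\SP\to T\to\MUk$.

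\begin{proposition}\label{prop:thom}
$T_{(p)}\in\Loc(BP)$.
\end{proposition}

\begin{proof}
Let $\cP'\subset\cP$ be the sub-Hopf algebra dual to the quotient by $(\xi_1,\dots,\xi_{k-1})$. Its primitives are spanned by the $P^0_t$ with $t\geq k$, and these lie in distinct degrees. Let $U\in H^0T$ be the Thom class. Since $T$ is a ring, $H^*T$ is a connected $\cP'$-module coalgebra, and $a\mapsto aU$ is a map of coalgebras $\cP'\to H^*T$.

The operation $P^0_t$ is a derivation that sends the first Chern class $x$ of a line bundle to $x^{p^t}$. By the splitting principle,
\[
P^0_tU=s_{p^t-1}\cdot U.
\]
For $t\geq k$ this is nonzero, by restriction to $D$ and Lemma \ref{lem:newton}. So $\cP'\to H^*T$ is injective on primitives, and is therefore injective. By the Milnor--Moore theorem \cite[Theorem 4.4]{MM65}, $H^*T$ is free over $\cP'$.

The elements $P^s_t$ with $s<t$ that are not in $\cP'$ are those with $s<t<k$, and there are finitely many of them. Choose a finite sub-Hopf algebra $\mathcal B$ containing them, and a finite spectrum $F$ for $\mathcal B$ as in (S2). Over a Hopf algebra, the tensor product of a free module with any module is free. So $H^*(T\otimes F)$ is free over both $\cP'$ and $\mathcal B$. By (S1) all of its groups $H(-;P^s_t)$ vanish, and by (S1) again it is free over $\cP$. By (S3), $T\otimes F\in\Loc(BP)$.

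Since $F$ has nonzero rational homology, the thick subcategory it generates contains $\SP_{(p)}$ \cite{HS98}. Hence $T_{(p)}\in\Loc(BP)$.
\end{proof}

\begin{proof}[Proof that (1) and (2) in Theorem \ref{thm:main} are equivalent]
If $A$ has trivial reduced mod $p$ $K$-theory, then so does every object of $\st{\Si A}$, and (2) fails.

Assume (1), and choose $k$ with $2k\geq m+2$. Let $\mathcal X$ be the localizing subcategory of spectra $E$ with $E/p\in\Loc(\Si A)$, and put $G=\Omega\BUk$. By Lemma \ref{lem:covers}, $\mathcal X$ contains $\Si\BUk$ and $\Si G$. By Lemma \ref{lem:bp} it contains $BP$, so by Proposition \ref{prop:thom} it contains $T$.

The spectrum $\MUk$ is the homotopy orbit spectrum of an action of $G$ on $\SP$. The bar filtration starts with $\SP$ and has higher quotients $\Sigma^j\Si G^{\wedge j}$ for $j\geq1$. Therefore the cofiber of $\SP\to\MUk$ lies in $\mathcal X$.

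In the Verdier quotient of spectra by $\mathcal X$, the map $\SP\to\MUk$ is thus an equivalence that factors through the zero object $T$. Hence $\SP\in\mathcal X$, which means that $\SP/p\in\Loc(\Si A)$. Lemma \ref{lem:loc} now gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weakest}]
Add disjoint base points, and let $A$ be the suspension of the cofiber of the map. Suppose that $\tilde K_*(A;\ZZ/p)\neq0$. Then $\tilde H_*(A;\FF_p)\neq0$, and $\SP/p\in\Loc(\Si A)$ by what we just proved. The $E_*$-acyclic spectra form a localizing subcategory, as do the $E^*$-acyclic spectra. One of these contains $\Si A$ and hence $\SP/p$. This forces $E/p=0$.
\end{proof}

\section{Unstable Bousfield classes in bounded height}

For a connected pointed space $A$, let $P_A$ be nullification with respect to $A$. Then $\un{A}$ is the class of spaces $X$ with $P_AX\simeq *$, and we call these spaces \emph{$A$-acyclic}. The class is closed under pointed colimits and retracts. We use four standard facts. The first three are in \cite[Sections 3 and 4]{Bou94} and \cite[Chapters 1 and 3]{DF96}, and the last is in \cite{DS95} and \cite[Chapter 4]{DF96}.

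\begin{enumerate}
\item[(U1)] A map to a connected space with $A$-acyclic fiber is a $P_A$-equivalence.
\item[(U2)] For connected $X$, the fiber of $X\to P_AX$ is $A$-acyclic.
\item[(U3)] If $X\in\un{\Sigma A}$, then $\Omega X\in\un{A}$.
\item[(U4)] If $X\in\un{\Sigma A}$, then $P_{\Sigma^2A}X$ is a product of abelian Eilenberg--MacLane spaces.
\end{enumerate}

Using the periodicity theorem \cite{HS98}, we fix finite pointed complexes $V_n$ of type $n$ and self maps $v_n\colon\Sigma^{d_n}V_n\to V_n$ as follows. Let $V_0=S^2$, and let $v_0$ be the map of degree $p$. Let $V_{n+1}$ be a suspension of the cofiber $C(v_n)$ that is high enough to carry a $v_{n+1}$-self map, with $d_{n+1}>0$. For $n\geq1$ and a pointed space $X$, let $\Phi_nX$ be the periodic spectrum with
\[
\Oi\Phi_nX=\colim_i\Map_*(\Sigma^{id_n}V_n,X).
\]
It is $p$-torsion, and its homotopy groups are the $v_n$-periodic homotopy groups of $X$.

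\begin{lemma}\label{lem:thick}
Let $\cK$ be a class of finite pointed complexes that is closed under equivalences, cofibers and retracts, and such that $K\in\cK$ if and only if $\Sigma K\in\cK$. If $\cK$ contains a complex $V$ with $\tilde H_*(V;\FF_p)\neq0$, then it contains $V_n$ for all large $n$.
\end{lemma}

\begin{proof}
By the Freudenthal suspension theorem, membership of $K$ depends only on $\Si K$ up to shift, and the finite spectra obtained in this way form a thick subcategory. It contains the nonzero spectrum $(\Si V)/p$. Now apply the thick subcategory theorem \cite{HS98}.
\end{proof}

From now until Proposition \ref{prop:key}, fix a connected $A$ with $\tilde H_m(A;\FF_p)\neq0$. By Lemma \ref{lem:loc} and Proposition \ref{prop:bousfield}, $K(M,i)$ is $A$-acyclic whenever $M$ is a $p$-power torsion abelian group and $i\geq m$.

Let $\cT$ be the class of pointed spaces whose homotopy groups at the base point are $p$-power torsion in degrees $\geq2$. It is closed under finite limits and filtered colimits. Write $\tau_{\geq r}X$ for the $(r-1)$-connected cover of $X$. For $X\in\cT$ and $r\geq m+2$, the map $\tau_{\geq r+1}X\to\tau_{\geq r}X$ has the $A$-acyclic fiber $K(\pi_rX,r-1)$. By (U1), whether $\tau_{\geq r}X$ is $A$-acyclic does not depend on $r\geq m+2$.

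\begin{definition}
A space $X\in\cT$ is \emph{almost $A$-acyclic} if $\tau_{\geq m+2}X$ is $A$-acyclic. It is \emph{virtually $A$-acyclic} if $\Omega^jX$ is almost $A$-acyclic for every $j\geq0$.
\end{definition}

\begin{lemma}\label{lem:virtual}
Let $F\to X\to B$ be a fiber sequence in $\cT$.
\begin{enumerate}
\item Suppose $F$ is almost $A$-acyclic. Then $X$ is almost $A$-acyclic if and only if $B$ is.
\item If two of $F$, $X$ and $B$ are virtually $A$-acyclic, then so is the third. In particular, $B$ is virtually $A$-acyclic if and only if $\Omega B$ is.
\item Virtually $A$-acyclic spaces are closed under retracts and filtered colimits.
\item For a $p$-torsion spectrum $E$, the space $\Oi E$ is virtually $A$-acyclic if and only if $E\in\Loc(\Si A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F'$ be the fiber of $\tau_{\geq m+3}X\to\tau_{\geq m+3}B$. It is $(m+1)$-connected, and $\tau_{\geq m+3}F'\simeq\tau_{\geq m+3}F$. So $F'$ is $A$-acyclic if $F$ is almost $A$-acyclic, and (1) follows from (U1). For (2), apply (1) to the iterated loops of $F\to X\to B$ and of $\Omega B\to F\to X$. Part (3) holds because $\tau_{\geq m+2}\Omega^j$ preserves retracts and filtered colimits. Part (4) combines Lemma \ref{lem:loc} with Proposition \ref{prop:bousfield}.
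\end{proof}

We can now separate virtual acyclicity into a stable condition at each finite height and one condition at infinity.

\begin{proposition}\label{prop:key}
A space $X\in\cT$ is virtually $A$-acyclic if and only if both of the following hold.
\begin{enumerate}
\item[(i)] $\Phi_nX\in\Loc(\Si A)$ for every $n\geq1$.
\item[(ii)] $\Map_*(V,X)$ is virtually $A$-acyclic for some finite $V$ with $\tilde H_*(V;\FF_p)\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cK$ be the class of finite pointed complexes $K$ such that $\Map_*(K,X)$ is virtually $A$-acyclic. By Lemma \ref{lem:virtual}, it has the closure properties of Lemma \ref{lem:thick}.

If $X$ is virtually $A$-acyclic, then $\cK$ contains $S^0$ and hence every finite complex. So (ii) holds, and (i) follows from parts (3) and (4) of Lemma \ref{lem:virtual}.

Conversely, assume (i) and (ii). By Lemma \ref{lem:thick}, $V_n\in\cK$ for large $n$. We show that $V_{n+1}\in\cK$ implies $V_n\in\cK$ for every $n\geq0$. Put $X_i=\Map_*(\Sigma^{id_n}V_n,X)$ and $X_\infty=\colim_iX_i$. The fiber of $X_i\to X_{i+1}$ is $\Map_*(\Sigma^{id_n}C(v_n),X)$, which is virtually $A$-acyclic. By induction on $i$, so is the fiber of $X_0\to X_i$. Passing to the colimit, so is the fiber of $X_0\to X_\infty$.

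If $n\geq1$, then $X_\infty=\Oi\Phi_nX$ is virtually $A$-acyclic by (i). If $n=0$, then $X_\infty$ is contractible because $X\in\cT$. In both cases $X_0$ is virtually $A$-acyclic. We conclude that $V_0=S^2$ lies in $\cK$, and hence so does $S^0$.
\end{proof}

\begin{proof}[Proof that (2) and (3) in Theorem \ref{thm:main} are equivalent]
Applying (3) to $\Oi\Sigma^m\SP/p$ gives (2), by Proposition \ref{prop:bousfield}.

Assume (2), so that $\Loc(\Si A)$ contains every $p$-torsion spectrum. Let $X$ be as in (3). Condition (i) of Proposition \ref{prop:key} is automatic. If $\Map_*(V,X)\simeq\Oi E$, then $\tau_{\geq2}E$ is $p$-torsion, so (ii) follows from Lemma \ref{lem:virtual}(4). Hence $\tau_{\geq m+2}X$ is $A$-acyclic. So are $K(\pi_{m+1}X,m+1)$ and $K(\pi_mX,m)$, and (U1) shows that $X$ is $A$-acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sullivan}]
By \cite[Theorem C]{Mil84}, $\Map_*(BC_p,Y)$ is contractible, so $Y$ is $L$-local. It therefore suffices to show that $X\to B\pi_1X$ is an $L$-equivalence. This map is the colimit over $B\pi_1X$ of the maps $\tilde X\to *$, where $\tilde X$ is the universal cover. So we must show that $L\tilde X\simeq *$.

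Let $F$ be the fiber of $\tilde X\to\tilde X[1/p]$. It is a $p$-torsion space. Choose $V$ with $\tilde H_*(V;\FF_p)\neq0$ such that $\Map_*(V,X)$ is an infinite loop space. The complex $V\wedge V_1$ is simply connected, and its reduced homology is nonzero, finite and $p$-power torsion. Hence
\[
\Map_*(V\wedge V_1,F)\simeq\Map_*(V\wedge V_1,X)\simeq\Map_*(V_1,\Map_*(V,X)),
\]
so $F$ is eventually stable. By Theorem \ref{thm:main} with $A=BC_p$ and $m=1$, $F$ is $BC_p$-acyclic. By (U1), $L\tilde X\simeq L(\tilde X[1/p])$. This is contractible because $\tilde X[1/p]$ is $\FF_p$-acyclic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The previous proof shows that $L$ takes every simply connected, eventually stable space to a point. So a map whose fibers are such spaces is an $L$-equivalence. In (1), the fiber of $F\to Y$ is the loop space of a $2$-connected eventually stable space. In (2), the fiber of $f$ is simply connected and has bounded height. Finally, $LY\simeq Y^\wedge_p$ and $LY'\simeq (Y')^\wedge_p$ by Miller's theorem.
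\end{proof}

The two parts of Theorem \ref{thm:compare} each need one consequence of (U4).

\begin{lemma}\label{lem:self}
Let $B$ be a connected space whose reduced integral homology is nonzero and $p$-power torsion. Then $\Sigma B$ is virtually $B$-acyclic.
\end{lemma}

\begin{proof}
Put $F_1=\Sigma B$, and define fiber sequences
\[
F_{i+1}\to F_i\to G_i=P_{\Sigma^{i+1}B}F_i.
\]
By (U2), $F_i\in\un{\Sigma^iB}$. By (U4), $G_i$ is a product of Eilenberg--MacLane spaces. All of these spaces lie in $\un{\Sigma B}$, so they are simply connected and $p$-torsion. By Lemma \ref{lem:virtual}(4), each $G_i$ is virtually $B$-acyclic.

Fix $j\geq0$. For large $i$, the space $\Omega^jF_i$ lies in $\un{\Sigma^{i-j}B}$ by (U3). It is then highly connected and $B$-acyclic, so it is almost $B$-acyclic. Descending induction on $i$, using Lemma \ref{lem:virtual}(1), shows that $\Omega^jF_1$ is almost $B$-acyclic.
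\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}(a)]
One implication is \eqref{eq:stabilize}. Suppose that $\Si X\in\st{\Si A}$ and that $X$ is not contractible. Then $X$ and $A$ both have nonzero reduced mod $p$ homology.

As an $H$-space, $X$ is a retract of $\Omega\Sigma X$. So $X$ is virtually $X$-acyclic by Lemma \ref{lem:self}. Proposition \ref{prop:key}, applied with $X$ in place of $A$, gives
\[
\Phi_nX\in\Loc(\Si X)\subset\Loc(\Si A)\qquad(n\geq1).
\]
Since $X$ has bounded height, a second application shows that $X$ is virtually $A$-acyclic.

By (U1), it remains to check that each $K(\pi_iX,i)$ is $A$-acyclic. Let $\pi_eX=H_eX$ be the first nonzero homotopy group. Then $\Sigma^e\pi_eX$ is a retract of $\Si X\otimes\ZZ$, so it lies in $\st{\Si X}$. Since $H_eX$ is a nonzero $p$-power torsion group, $H_{e+1}(X;\FF_p)\neq0$. So $\Sigma^i\pi_iX\in\st{\Si X}$ for $i>e$ as well. Now apply Proposition \ref{prop:bousfield}.
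\end{proof}

\begin{lemma}\label{lem:desuspend}
Let $X$ be the suspension of a connected space, and suppose that $\Si X\in\st{\Si A}$. If $\Sigma X$ is $A$-acyclic, then so is $X$.
\end{lemma}

\begin{proof}
By (U4), $G=P_{\Sigma X}X$ is an infinite loop space. It is $X$-acyclic, so $\Si G\in\st{\Si X}\subset\st{\Si A}$. Hence $G$ is $A$-acyclic, by the converse to \eqref{eq:stabilize}. Since $\Sigma X$ is $A$-acyclic, $X\to G$ is a $P_A$-equivalence.
\end{proof}

The next proof adapts the argument by which the Bousfield--Kuhn functor factors telescopic localization through $\Oi$ (see \cite{Kuh08}).

\begin{proof}[Proof of Theorem \ref{thm:compare}(b)]
Again suppose that $\Si X\in\st{\Si A}$. Let $\cK$ be the class of finite pointed complexes $K$ such that $X\wedge K$ is $A$-acyclic. By Lemma \ref{lem:desuspend}, it satisfies the hypotheses of Lemma \ref{lem:thick}. So $V_n\in\cK$ for large $n$. We show that $V_{n+1}\in\cK$ implies $V_n\in\cK$ for $n\geq1$.

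Let $Y$ be a pointed space with $\Map_*(A,Y)\simeq *$. Fix $i\geq1$, put $d=d_n$, and define
\[
h(Z)=\pi_i\Map_*(Z\wedge V_n,Y)\qquad\text{for }Z\in\un{X}.
\]
Since $C(v_n)\in\cK$, the space $\Map_*(Z,\Map_*(C(v_n),Y))$ is contractible for $Z=X$, and hence for all $Z\in\un{X}$. So $v_n$ induces an isomorphism $\sigma\colon h(Z)\to h(\Sigma^dZ)$ that is natural in $Z\in\un{X}$.

Let $Q_j=\Omega^{jd}\Sigma^{jd}X$, which lies in $\un{X}$ by (U3). Let $e_j\colon\Sigma^{jd}Q_j\to\Sigma^{jd}X$ be the evaluation map. For $g\in h(X)$, set
\[
g_j=\sigma^{-j}e_j^*\sigma^jg\in h(Q_j).
\]
The restriction of $e_{j+1}$ along $Q_j\to Q_{j+1}$ is $\Sigma^de_j$. By the naturality of $\sigma$, the class $g_{j+1}$ restricts to $g_j$. The Milnor sequence shows that $g=g_0$ extends over $\colim_jQ_j=QX$. But $QX$ is $A$-acyclic by Proposition \ref{prop:bousfield}, so $h(QX)=0$ and $g=0$. As $i$ and $Y$ were arbitrary, $\Sigma X\wedge V_n$ is $A$-acyclic. Thus $V_n\in\cK$.

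We conclude that $C(v_0)\in\cK$. The cofiber sequence $X\wedge C(v_0)\to\Sigma^3X\xrightarrow{p}\Sigma^3X$ shows that the second map is a $P_A$-equivalence. Its telescope is contractible, because $X$ is $p$-torsion. So $S^3\in\cK$, and therefore $S^0\in\cK$.
\end{proof}

We finish with the analog of Theorem \ref{thm:main}(3) for higher Eilenberg--MacLane spaces.

\begin{theorem}\label{thm:em}
Let $k\geq1$, and let $X$ be a $(k-1)$-connected $p$-torsion space of bounded height with $\Phi_nX=0$ for $1\leq n<k$. Then $X\in\un{K(\ZZ/p,k)}$.
\end{theorem}

\begin{proof}
Put $A=K(\ZZ/p,k)$. By Proposition \ref{prop:key} and (U1), it is enough to show that $\Phi_nX\in\Loc(\Si A)$ for $n\geq k$. The spectrum $\Phi_nX$ lies in $\Loc(T(n))$. Moreover, $T(n)$-localization is an equivalence from $\Loc(T(n))$ to $T(n)$-local spectra, with inverse $M^f_n\SP\otimes-$ \cite{Bou01,Kuh08}. So it suffices to show that $A$ generates the $T(n)$-local category.

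Let $E$ be $T(n)$-local with $\tilde E^*(A)=0$. Its endomorphism ring $R$ is $T(n)$-local and satisfies $\tilde R^*(A)=0$. The spectrum $\Si A$ is $T(n)$-locally dualizable \cite{CSY22}, and its $K(n)$-homology is nonzero \cite{RW80}. The K\"unneth isomorphism therefore gives $K(n)_*R=0$. By the nilpotence theorem \cite{HS98}, a $K(n)$-acyclic ring spectrum is $T(n)$-acyclic. So $R=0$ and $E=0$.
\end{proof}

Taking $k=2$, and using \eqref{eq:stabilize} with Lee's theorem that $K(\ZZ/p,2)$ has trivial stable cohomotopy, we obtain a stable counterpart of Theorem \ref{thm:sullivan}.

\begin{corollary}
Let $X$ be a simply connected $p$-torsion space of bounded height with trivial $v_1$-periodic homotopy groups. Then every map from $\Si X$ to a finite spectrum is null.
\end{corollary}

\end{document}
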